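# Flat bundles over surfaces with high-dimensional fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed connected smooth manifold of dimension at least 5. A smooth $M$-bundle over a closed orientable surface of genus at least 2 is shown to be flat whenever the outer action of the surface group on $\pi_1(M)$ is not faithful. The base is not stabilized and no covering is taken. In particular, if $\operatorname{Out}(\pi_1M)$ is finite, then every $M$-bundle over such a surface is flat, so no Milnor–Wood inequality holds for $M$. Faithful actions and fibers of dimension 2, 3 or 4 are not treated.

## 1. Introduction

A smooth bundle with closed fiber $M$ is *flat* if it has a smooth foliation complementary to the fibers. Equivalently, it is induced by a homomorphism from the fundamental group of the base to $\operatorname{Diff}(M)$. Every bundle over a circle is flat. Over a surface of genus $h\ge 1$, an oriented circle bundle is flat exactly when its Euler number is at most $2h-2$ in absolute value, by Milnor [Mi] and Wood [Wo].

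It is a basic problem to decide what happens for other fibers. A closely related problem asks which groups of mapping classes can be realized by diffeomorphisms. See the survey of Mann and Tshishiku [MT]. We show that in high dimensions an obstruction can arise only when the whole surface group acts faithfully on $\pi_1(M)$.

**Theorem 1.1 (Main Theorem).** *Let $B$ be a closed orientable surface of genus at least 2. Let $E\to B$ be a smooth bundle whose fiber $M$ is closed and connected, of dimension $n\ge5$. If the monodromy $\pi_1(B)\to\operatorname{Out}(\pi_1M)$ is not injective, then $E$ has a $C^\infty$ flat structure.*

The kernel need not contain a simple loop, and the monodromy in $\pi_0\operatorname{Diff}(M)$ may be injective. For many fibers the hypothesis is automatic, and both problems are then settled completely for these bases.

**Corollary 1.2.** *Let $M$ and $B$ be as above, and suppose that $\operatorname{Out}(\pi_1M)$ contains no copy of $\pi_1(B)$. Then every smooth $M$-bundle over $B$ is flat, and every homomorphism $\pi_1(B)\to\pi_0\operatorname{Diff}(M)$ lifts to $\operatorname{Diff}(M)$.*

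The second statement holds because every such homomorphism is the monodromy of a bundle. The corollary applies, for example, when $\pi_1(M)$ is finite, cyclic, or the group of a closed hyperbolic manifold of dimension at least 3.

To prove the theorem we lift generators of $\pi_1(B)$ and then remove the error in the surface relation. There are three building blocks, called the Frame, the Sieve and the Drain. They are stated and assembled in Section 4 and constructed in Sections 5–8.

## 2. Brief survey of earlier work

### 2.1. Changing the base

Thurston [Th] proved that the universal cover of $\operatorname{Diff}_0(M)$ is perfect. Hence a bundle over a surface becomes flat after enough trivial handles are added to the base. Kotschick and Morita [KM] used this to construct flat surface bundles of nonzero signature. Meigniez [Me] and Freedman [Fr] obtain flat bundles in higher dimensions after controlled cobordisms of the base. In Theorem 1.1 the base is fixed, and its genus is the smallest possible (Section 9).

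### 2.2. Uniform perfectness

Burago, Ivanov and Polterovich [BIP] and Tsuboi [Ts] bound commutator length in $\operatorname{Diff}_0(M)$ for closed manifolds of dimension other than 2 and 4. Those results do not involve monodromy. We use the displacement theorem of [BIP]. The idea of factoring an isotopy by general position, which appears in Section 5, also comes from these papers. Moving a perturbation along the orbits of a diffeomorphism by conjugation goes back to Mather [Ma].

## 3. Basic notation and facts

### 3.1. Lifts

Write $\pi=\pi_1(B)$, and let $G$ be the universal cover of $\operatorname{Diff}_0(M)$. For $U\subset M$ open, $G(U)$ is the subgroup of classes represented by isotopies with compact support in $U$. For $X$ closed, put $G_X=G(M\setminus X)$. Elements with disjoint supports commute.

Consider based loops in $B$ with a trivialization of $E$ along the loop, up to homotopies that keep the holonomy fixed. They form a group $\mathcal E$, which acts on $M$ by holonomy. There is an exact sequence
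$$1\to G\to\mathcal E\to\pi\to1,$$
and $\mathcal E$ acts on $G$ by conjugating isotopies. A splitting gives a flat bundle isomorphic to $E$. Indeed, lifts of the generators give an isomorphism over the 1-skeleton, and the obstruction over the 2-cell is the value of the relator.

We use the presentation of $\pi$ with the single relation
$$x_1x_2x_3x_4\,\omega=x_4x_3x_2x_1 ,$$
where $\omega$ is the product of the commutators of the remaining $h-2$ pairs of generators. Change generators by
$$x_1=p,\qquad x_2=qp^{-1},\qquad x_3=\omega sq^{-1},\qquad x_4=ts^{-1}\omega^{-1}. \tag{1}$$
The relation becomes $L=t$, where
$$L=p\,q\,p^{-1}\omega\, s\,q^{-1}t\,s^{-1}.$$
From now on the *generators* are $p,q,s,t$ and the letters of $\omega$. The same symbols denote chosen lifts to $\mathcal E$, and $r=t^{-1}L\in G$.

**Lemma 3.1.** *If the lifts satisfy $L=g^{-1}tg$ for some $g\in G$, then $E$ is flat.*

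*Proof.* Replace $x_1,x_2,x_3,x_4$ by $x_1g,\ g^{-1}x_2,\ x_3g,\ g^{-1}x_4$. The left side of the relation is unchanged, and the right side becomes $g^{-1}tg$. ∎

The word $r$ contains each generator once with each sign, and it defines a cell structure on $B$ with one vertex. A *labelled graph* is a graph mapped to the 1-skeleton by a combinatorial immersion. Words are read along paths from right to left. The cyclic order of half-edges at the vertex of $B$ makes a labelled graph into a ribbon graph. Its *genus* is the genus of the resulting oriented surface.

### 3.2. Shears

A *shear* in a chart $D\cong\mathbb R^{n-1}\times\mathbb R$ is a compactly supported isotopy preserving each line $\{x\}\times\mathbb R$. Shears in charts contained in $U$ generate $G(U)$. To see this, cut an isotopy into $C^1$-small pieces, fragment these into charts, and change one coordinate at a time.

Shears fragment along any open cover of $\mathbb R^{n-1}$. Let $f_\tau$ be a shear, let $\beta_1,\dots,\beta_l$ be a partition of unity on $\mathbb R^{n-1}$, and put
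$$F_{i,\tau}(x,y)=f_{\tau(\beta_1(x)+\dots+\beta_i(x))}(x,y).$$
Then $f$ is the product of the shears $F_{i-1}^{-1}F_i$. The $i$th factor is supported in the part of the support of $f$ lying over $\operatorname{supp}\beta_i$. The same argument applies to isotopies preserving the fibers of the other projection.

### 3.3. General position

Throughout, $\dim$ means packing dimension [Fa]. It is stable under countable unions, subadditive on products, and not increased by smooth maps.

Let $O\subset M$ be open. Choose a smooth $\beta\ge0$ that is positive exactly on $O$, and vector fields $\xi_i$ spanning $TM$. A *generic move in $O$* is the time-one flow $\phi_\tau$ of $\beta\sum\tau_i\xi_i$, for almost every small $\tau$.

**Lemma 3.2.** *Let $X\subset O$. Let $\rho$ be a submersion from an open subset of $M$ to a $\nu$-manifold, and let $Y$ be a subset of that manifold. A generic move $\phi$ in $O$ satisfies*
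$$\dim\{x\in X:\rho\phi(x)\in Y\}\le\dim X+\dim Y-\nu .$$
*The set is empty if the right side is negative.*

*Proof.* Fix $a>\dim X+\dim Y$. Split $X\times Y$ into countably many pieces, each covered by $O(\delta^{-a})$ balls of radius $\delta$, on which $\tau\mapsto\rho\phi_\tau(x)$ is uniformly submersive. A given ball contains a solution of $\rho\phi_\tau(x)=y$ only for a set of $\tau$ of measure $O(\delta^\nu)$. The expected number of such balls is therefore $O(\delta^{\nu-a})$. Apply Markov's inequality and the Borel–Cantelli lemma with $\delta=2^{-i}$. ∎

The same proof applies to isotopies, with time counted as one more dimension.

### 3.4. A Smale diffeomorphism

Put
$$k=\lfloor (n-1)/2\rfloor,\qquad d=n-1-k=\lfloor n/2\rfloor,\qquad \varepsilon=1/10 .$$
Then $k\le d\le n-3$. Fix a self-indexing Morse function on $M$ with one minimum, and let $M_i$ be its sublevel set at $i+\frac12$. This handlebody can be isotoped into any neighborhood of an $i$-dimensional spine.

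We recall Smale's isotopy construction [Sm], [SS]. Let $\psi_T$ be a downward Morse–Smale gradient-like flow that is linear near the critical points. Any diffeomorphism is isotopic to some $u_0$ that takes unstable manifolds transversely to stable manifolds. There are finitely many intersections between manifolds of equal index, and near these $u_0$ can be made an affine product map. For large $T$, the map $u=\psi_Tu_0\psi_T$ has two properties.

- It satisfies $u(M_i)\subset\operatorname{int}M_i$.
- Along orbits that stay in $M_i\setminus M_{i-1}$, it is given by finitely many affine product maps between boxes $D^i\times D^{n-i}$, which expand the first factor and contract the second.

The number of affine maps does not depend on $T$, while their rates tend to infinity with $T$. The maximal invariant set $\Omega_i$ in $M_i\setminus M_{i-1}$ is therefore locally contained in a product of two sets of dimension less than $\varepsilon$, once $T$ is large. Its unstable set has dimension at most $i+\varepsilon$, and its stable set has dimension at most $n-i+\varepsilon$. Every orbit tends to some $\Omega_i$ in each time direction.

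Fix a lift $u\in\mathcal E$ of the generator $t$ that acts as such a diffeomorphism. Let $A_i=\bigcap_{j\ge0}u^jM_i$, and let $R_i$ be the set of points whose forward orbit never enters $M_i$. These are compact invariant sets with
$$\dim A_i\le i+\varepsilon,\qquad \dim R_i\le n-1-i+\varepsilon .$$
Compact subsets of $M\setminus R_i$ converge to $A_i$ under iteration. Write
$$A=A_k,\qquad R=R_k,\qquad \Omega=\Omega_0\cup\dots\cup\Omega_k\subset A.$$
Then $\dim\Omega\le2\varepsilon$, and $u$ acts freely and properly on $M\setminus(A\cup R)$.

For a $u$-invariant open set $O$ and $a,b\in G(O)$, write $a\sim_Ob$ if
$$b=(u^{-1}gu)\,a\,g^{-1}\quad\text{for some } g\in G(O).$$
This says that $g$ conjugates $ua$ to $ub$. Equivalences in disjoint invariant sets can be multiplied together. Taking $g=ub^{-1}u^{-1}$ gives
$$ba\sim_O a\,(ubu^{-1}). \tag{2}$$
In particular $b\sim_Ou^jbu^{-j}$ for every $j$.

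## 4. Building blocks and overall argument

We state three propositions, to be proved later, and deduce the theorem from them. The first gives lifts for which the relation already holds near a certain invariant set.

**Proposition 4.1 (Frame).** *Assume the hypotheses of Theorem 1.1. There is a finite connected labelled graph $\Gamma$ of genus at least 2, with a vertex $0$ whose only edge is an outgoing $t$-edge. There are embeddings $e_a:M_1\to M$ indexed by its vertices, an extension of $e_0$ to an embedding of $M_k$, and lifts of the generators, with the following properties.*

1. *All these embeddings have image in $M\setminus(A\cup R)$. The sets $e_a(M_1)$ are pairwise disjoint, and so are the translates $u^je_0(M_k)$. Each $e_a$ is either the restriction of some $u^je_0$ or has image missing all these translates.*
2. *The set $e_0(\Omega)$ misses $R_1$.*
3. *If an edge from $a$ to $b$ has label $y$, then $ye_a=e_b$ near $A_1$. Also $se_0=\mathrm{id}$ near $A$.*
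4. *We have $L=u$ and $t=uf$ with $f\in G_Z$, where $Z$ is a compact $u$-invariant set containing $A$, $R$, $e_0(A)$ and every $e_a(A_1)$.*

The second moves an error off a set of codimension greater than one.

**Proposition 4.2 (Sieve).** *Let $W$ be an open set whose $u$-translates are pairwise disjoint, and let $O$ be their union. Let $N^+$ be an open set in which every forward orbit from $W$ eventually stays. Suppose that $\dim(u^jW\setminus N^+)<n-1$ for all large $j$. Then every element of $G(W)$ is $\sim_O$ equivalent to an element of $G(O\cap N^+)$.*

The third removes an error supported near a graph.

**Proposition 4.3 (Drain).** *Let $\Gamma$ be a finite connected labelled graph of genus at least 2, with a vertex $0$. Let $U$ be the interior of an $n$-dimensional 1-handlebody. Suppose that $e_a:U\to M$ are embeddings with disjoint images, and that $ye_a=e_b$ for each $y$-edge from $a$ to $b$. For any $c\in G(e_0U)$, the lifts can be multiplied on the left and right by elements of $G(\bigcup_ae_aU)$ so that $r$ becomes $rc$.*

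*Proof of Theorem 1.1.* Start with the Frame. Choose an open set $W_0$ with $f\in G(W_0)$ and $\overline W_0\cap Z=\emptyset$, and let $O_0$ be its $u$-orbit. By properness, every compact subset of $Z\setminus(A\cup R)$ has a neighborhood missing $O_0$. So we can take $N=\operatorname{int}u^jM_k$ with $j$ large enough that $e_0(N)$ misses $O_0$ and $se_0=\mathrm{id}$ on $N$.

For $g\in G(N)$ put $g^\sharp=s^{-1}gs\in G(e_0N)$. The letter $t$ occurs once in $L$, followed only by $s^{-1}$. Multiplying the lift $t$ on the right by $g^\sharp$ therefore gives
$$L=u\,g,\qquad t=u\,f\,g^\sharp. \tag{3}$$
We choose $g=g_0g_1g_2$ in three steps.

*Step 1.* Choose $j$ with $u^j\overline W_0\subset N$, and put $g_0=u^jfu^{-j}$. Then $f\sim_{O_0}g_0$. The element $g_0^\sharp$ is supported in $W_1=e_0(u^jW_0)$. Let $O_1$ be the orbit of $W_1$. It misses $O_0$.

*Step 2.* Put $N^+=\{z\in N:e_0(z)\notin R_1\}$. This open set contains $\Omega$, and its complement in $N$ has dimension at most $n-2+\varepsilon$. The Sieve gives $g_1\in G(O_1\cap N^+)$ with $g_0^\sharp\sim_{O_1}g_1$.

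Choose an open set $W_2$ with $g_1^\sharp\in G(W_2)$ and $\overline W_2\subset e_0(O_1\cap N^+)$. Let $O_2$ be its orbit. It misses $O_0$. It also misses $O_1$, because $W_1\cap W_2=\emptyset$ and the translates of $e_0(N)$ are disjoint.

*Step 3.* The closures of $W_1$ and $W_2$ miss $e_0(A)$. So we can take $U=\operatorname{int}u^lM_1\subset N$ with $l$ large enough that:

- all the sets $e_a(U)$ miss $O=O_0\cup O_1\cup O_2$;
- the edge identities of the Frame hold on $U$.

Since $\overline W_2$ misses $R_1$, some $g_2=u^ig_1^\sharp u^{-i}$ lies in $G(U\cap O_2)$. Then $g_1^\sharp\sim_{O_2}g_2$ and $g_2^\sharp\in G(e_0U)$.

Put $\kappa=fg_0^\sharp g_1^\sharp$. The three equivalences give $\kappa\sim_Og$. The element $g_2^\sharp$ commutes with $G(O)$, so (3) gives
$$t=u\,g_2^\sharp\,\kappa,\qquad r=\kappa^{-1}g\,(g_2^\sharp)^{-1}.$$
The edge identities still hold on $U$, except for the edge at vertex $0$. That one is restored by replacing $e_0|_U$ with $e_0g_2^{-1}|_U$, which has the same image.

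Apply the Drain with $c=g_2^\sharp$. Now $r=\kappa^{-1}g$, and $t$ has been multiplied by elements supported outside $O$. Thus
$$t=u'\kappa,\qquad L=tr=u'g,$$
where $u'$ agrees with $u$ on $O$. Since $\kappa\sim_Og$, these two elements are conjugate by an element of $G(O)$. Lemma 3.1 completes the proof. ∎

## 5. A factorization lemma

Let $X_1,\dots,X_4\subset M$ be compact, and write $X_{[a,b]}=X_a\cap\dots\cap X_b$. Call $g\in G$ *admissible* if
$$X_{[1,i]}\cap gX_{[i+1,4]}=\emptyset\qquad(i=1,2,3).$$

**Lemma 5.1.** *Suppose that $\dim X_i\le d+\varepsilon$ and $\dim(X_i\cap X_{i+1})\le1+\varepsilon$ for all $i$. If $1$ and $g$ are admissible, then $g$ lies in the product set $P=G_{X_1}G_{X_2}G_{X_3}G_{X_4}$.*

*Proof.* Admissibility is an open condition, and $1+(d+\varepsilon)+(1+\varepsilon)<n$. By general position, $1$ and $g$ are joined by a path of admissible elements. Subdivide this path and fragment it into shears in small charts. It then suffices to prove that $fg'\in P$ in the following situation: $g'\in P$, the element $f$ is a shear in a chart $D$, and for each $i$ the set $\overline D$ misses $X_{[1,i]}$ or $g'X_{[i+1,4]}$.

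Write $g'=k_1k_2k_3k_4$ with $k_i\in G_{X_i}$. Put
$$\gamma_i=k_1\cdots k_i,\qquad Y_i=\gamma_{i-1}X_i=\gamma_iX_i.$$
The $Y_i$ satisfy the same dimension bounds as the $X_i$. Moreover $Y_{[1,i]}=X_{[1,i]}$ and $Y_{[i,4]}=g'X_{[i,4]}$.

We can change the factorization without changing $g'$. Given $a<b$ and $\phi\in G_{Y_a\cup Y_b}$, replace $\gamma_i$ by $\phi\gamma_i$ for $a\le i<b$. The new factors still lie in the groups $G_{X_i}$. The sets $Y_i$ with $a<i<b$ are moved by $\phi$, and the others stay fixed. Call this an *$(a,b)$-move*.

Let $C\subset D$ be a compact box containing the support of $f$. Let $\rho:D\to\mathbb R^{n-1}$ be the projection, and write $\widehat Y=\rho(Y\cap C)$. We claim that the factorization can be chosen so that
$$\widehat Y_1\cap\widehat Y_2\cap\widehat Y_3\cap\widehat Y_4=\emptyset. \tag{4}$$

The set $\overline D$ misses $Y_1\cap Y_2$ or $Y_3\cap Y_4$. By symmetry, assume the latter. If $\overline D$ misses $Y_4$, then (4) holds. Otherwise $\overline D$ misses $Y_{[1,3]}$. We make three generic moves, using Lemma 3.2 and the inequality $d+1+3\varepsilon<n-1$.

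1. In $\overline D$, the set $Y_2\cap Y_3$ misses $Y_1\cup Y_4$. A generic $(1,4)$-move makes $\widehat{Y_2\cap Y_3}$ miss $\widehat Y_1$.
2. The compact set $Y_3\cap C\cap\rho^{-1}\widehat Y_1$ now misses $Y_2\cup Y_4$. A generic $(2,4)$-move near it makes $\widehat Y_3$ miss $\widehat{Y_1\cap Y_2}$. It also gives
$$\dim(\widehat Y_1\cap\widehat Y_3)\le 2d+2\varepsilon-(n-1)\le1+2\varepsilon .$$
3. The compact set $Y_2\cap C\cap\rho^{-1}(\widehat Y_1\cap\widehat Y_3)$ now misses $Y_1\cup Y_3$. A generic $(1,3)$-move near it makes $\widehat Y_2$ miss $\widehat Y_1\cap\widehat Y_3$.

This proves (4). The complements of the $\widehat Y_i$ cover $\mathbb R^{n-1}$, so §3.2 gives $f=f_1f_2f_3f_4$ with $f_i\in G_{Y_i}$. Therefore
$$fg'=\prod_{i=1}^4\big(\gamma_{i-1}^{-1}f_i\gamma_{i-1}\big)k_i\in P.\qquad∎$$

## 6. The Frame

We prove Proposition 4.1. We first arrange everything except the identity $L=u$, which will come from Lemma 5.1.

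### 6.1. The graph

Let $K\lhd\pi$ be the kernel of the action of $\pi$ on isotopy classes of embeddings $M_1\to M$.

**Lemma 6.1.** *The group $K$ is nontrivial.*

*Proof.* Take a nontrivial element of $\pi$ acting trivially in $\operatorname{Out}(\pi_1M)$. It preserves every homotopy class of maps $M_1\to M$. Homotopic embeddings of a graph in $M$ are isotopic. The only further data are the orientation of the 0-handle and one of two framings for each 1-handle. So the number of isotopy classes in a homotopy class is uniformly bounded, and some positive power of the element lies in $K$. This power is nontrivial because $\pi$ is torsion-free. ∎

A nontrivial normal subgroup of $\pi$ is not contained in $\langle t\rangle$. Fix an element of $K\setminus\langle t\rangle$. Represent it by a reduced word $w$ with the least possible number of letters $p^{\pm1},q^{\pm1},s^{\pm1}$. Take $m$ greater than the length of $w$ plus 2, and form the freely reduced words
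$$\beta=q^{-1}t^mw\,t^{-m}q,\qquad \alpha=\beta\,t^{2m}\beta .$$
The word $\beta$ represents an element of $K$.

To build $\Gamma$, begin with a path of $t$-edges with vertices $0,1,\dots,8m$. For $j=m,2m,5m,6m$, attach an arc reading $\alpha$ from $j$ to $j+2m$. Both ends of each arc are attached by an outgoing $q$-edge, so they lie on the same side of the path. The arcs form two interleaved pairs. Hence $\Gamma$ has genus 2.

**Lemma 6.2.** *No path in $\Gamma$ reads a cyclic subword of $r$ containing four or more of the letters $p^{\pm1},q^{\pm1},s^{\pm1}$.*

*Proof.* We may assume that the subword begins and ends with such letters. It contains no $t^{\pm2}$, so the path lies inside one copy of $w$, traversed in one direction or the other. The relator contains six such letters in all. Replacing the subword by the inverse of its complement would contradict the choice of $w$. ∎

Enlarge $\Gamma$ to a labelled graph $\Gamma^+$ by attaching trees in two stages. First make it possible to read $\omega^{-1}$ from the end of every $p$-edge. Then extend so that every vertex lies on a bi-infinite line of $t$-edges. There are finitely many such lines and finitely many other edges. Call the line through $0$ the *main line*.

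### 6.2. The embeddings

Choose $e_0:M_k\to M$ so that $se_0$ is isotopic to the inclusion. Transport the isotopy class of $e_0|_{M_1}$ along the edges of $\Gamma^+$. This is consistent because $\beta$ represents an element of $K$.

Choose representatives $e_a$ so that $ue_a=e_b$ along each $t$-edge. This amounts to choosing one embedding for each line. The *zone* of a vertex is the image of its embedding, where on the main line we use all of $u^je_0(M_k)$. We can arrange three conditions.

- The zones lie in $M\setminus(A\cup R)$ and are pairwise disjoint.
- Zones at ends of edges not labelled $t$ miss $M_k$.
- The set $e_0(\Omega)$ misses $R_1$.

Indeed, since $2k<n$, the finitely many spines can be pushed off $u^{-j}M_k$ for any fixed $j$. Since $k+d+\varepsilon<n$, generic spines miss $A\cup R$. They also embed disjointly in the manifold $(M\setminus(A\cup R))/u$. Shrink the handlebodies towards their spines. A final small move gives the third condition, since $\dim\Omega+\dim R_1<n$.

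Take $t=u$. Choose each other lift $y$ so that $ye_a=e_b$ on $M_1$ for every $y$-edge, and so that $se_0=\mathrm{id}$ on $M_k$. For a given $y$, these requirements have disjoint domains and disjoint ranges, and each holds up to isotopy. At most one domain is not a 1-handlebody, and $k+2<n$. So general position and isotopy extension let us meet them simultaneously. Let $\Delta_y$ be the union of their domains.

Put
$$Z=A\cup R\cup\bigcup_{j\in\mathbb Z}u^je_0(A)\cup\bigcup_{a\in\Gamma^+}e_a(A_1).$$
This set is compact and $u$-invariant. It satisfies $\dim Z\le d+\varepsilon$ and $\dim(Z\setminus R)\le k+\varepsilon$.

### 6.3. Four equations

Precompose $q$, then $s$, then $p$ with generic moves in the complements of $\Delta_q$, $\Delta_s$ and $\Delta_p$ respectively. Consider the following equations in $z_1,\dots,z_4\in Z$:
$$\text{(E1)}\ \ uz_1=qz_2,\qquad \text{(E2)}\ \ \omega sz_2=pz_3,\qquad \text{(E3)}\ \ qz_3=z_4,\qquad \text{(E4)}\ \ usz_1=pz_4 .$$

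**Lemma 6.3.** *The solutions of each equation, in its two unknowns, form a set of dimension at most $1+\varepsilon$. No three of the equations have a common solution.*

*Proof.* Call a solution of one equation *prescribed* if each of $p,q,s$ that occurs is applied at a point of its set $\Delta$. Both unknowns then lie in zones. Call any other solution *free*.

Since $k+d+2\varepsilon<n$, Lemma 3.2 shows that both unknowns of a free solution lie in $R$. For (E1) and (E3) this uses the genericity of $q$. For (E2) and (E4) it uses the genericity of $p$ when $p$ is applied outside $\Delta_p$. When $p$ is applied inside $\Delta_p$, the genericity of $s$ excludes free solutions altogether. By the same lemma, the free solutions have dimension at most $2d+2\varepsilon-n\le2\varepsilon$.

In a prescribed solution, at least one unknown lies in a zone off the main line, and hence in some $e_a(A_1)$. This proves the first assertion.

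Any three of the equations form a chain through shared unknowns. So a common solution is free for all three or prescribed for all three.

Suppose it is free. One of the equations is (E1) or (E3). It confines both its unknowns to sets of dimension at most $2\varepsilon$ that do not depend on $p$. Another is (E2) or (E4), and it shares one of these unknowns. For generic $p$ there is no such solution, since $d+3\varepsilon<n$.

Suppose it is prescribed. In (E2) or (E4), the map $s$ cannot be applied in $e_0(M_k)$, because $\omega^{-1}pz_3$ and $pz_4$ lie in zones missing $M_k$. Zones are disjoint, so each equation gives a path in $\Gamma^+$ between the vertices whose zones contain its unknowns. For (E1), …, (E4) these paths read, respectively,
$$q^{-1}t,\qquad p^{-1}\omega s,\qquad q,\qquad s^{-1}t^{-1}p .$$
These are consecutive pieces of the cyclic word $r$. Any three contain at least four letters $p^{\pm1},q^{\pm1},s^{\pm1}$. Trim the combined path so that it begins and ends with such letters. It is reduced, so it cannot enter the attached trees. This contradicts Lemma 6.2. ∎

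### 6.4. Correcting the lifts

Return to the generators (1). Put
$$S_j=x_{j+1}\cdots x_4\,\omega,\qquad Z_j=x_j\cdots x_1Z,\qquad X_j=S_j^{-1}Z_{j-1}.$$
Thus $Z_0,Z_1,Z_2,Z_3$ are $Z,\ pZ,\ qZ,\ \omega sZ$.

The intersections $X_3\cap X_4$, $X_2\cap X_3$ and $X_1\cap X_2$ are parametrized by the solutions of (E1), (E2) and (E3). For $g=L^{-1}u$, the intersection $X_1\cap gX_4$ is parametrized by the solutions of (E4), since $X_4=sZ$ and $LX_1=pZ$.

If $1$ were not admissible, then (E1), (E2), (E3) would have a common solution. If $g$ were not admissible, then (E4) and two of the others would have one. Lemmas 6.3 and 5.1 therefore give
$$L^{-1}u=k_1k_2k_3k_4,\qquad k_j\in G_{X_j}.$$

Replace $x_j$ by $x_j\,S_jk_jS_j^{-1}$. The new value of $L$ is $Lk_1k_2k_3k_4=u$. Since $S_jk_jS_j^{-1}\in G_{Z_{j-1}}$, each product $x_j\cdots x_1$ changes by right multiplication by an element of $G_Z$. These products are $p$, $q$, $\omega s$ and $t$, and the letters of $\omega$ do not change.

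Hence $t=uf$ with $f\in G_Z$, and all the prescribed identities persist near $Z$. This proves Proposition 4.1. ∎

## 7. The Sieve

We prove Proposition 4.2. Put $W^{(j)}=W\cap u^{-j}N^+$. It suffices to write a given $e\in G(W)$ as
$$e=e_l\cdots e_1,\qquad e_i\in G(W^{(j_i)}),\qquad 0\le j_1<\dots<j_l. \tag{5}$$
Indeed, use (2) to move the whole product forward $j_1$ steps. Then move $e_l\cdots e_2$ forward another $j_2-j_1$ steps, and so on. Factors in different translates of $W$ commute, so
$$e\sim_O\prod_i u^{j_i}e_iu^{-j_i}\in G(O\cap N^+).$$

By §3.2, it is enough to obtain (5) for a shear $e$, with all indices above any given bound. Let $e$ be supported in a box $C=C'\times I$, and let $C^+$ be a slightly larger compact box in the same chart. Put $c=2^{n-1}$.

Choose $5c$ finite blocks of large indices, each block lying above the previous one, so that for each block the sets $W^{(j)}$ cover $C^+$. This is possible because every point of $W$ lies in $W^{(j)}$ for all large $j$. Let $\delta$ be a Lebesgue number for all these covers. We will write $e$ as a product of $5c$ factors, and assign the blocks to them from right to left.

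Cover $C'$ by $c$ finite families of open cubes, where the cubes in each family are disjoint and have diameter much less than $\delta$. Fragment $e$ accordingly into $c$ shears. Let $b$ be one of them. It is supported in disjoint tubes $Q\times I$.

Fix a large index $j$. The compact set $C^+\setminus W^{(j)}$ has dimension less than $n-1$, so its projection is nowhere dense. Each $Q$ therefore contains an open cube $Q'$ with $Q'\times I\subset W^{(j)}$. Choose an isotopy $\sigma$ that preserves the last coordinate, is supported in slightly longer tubes over the cubes $Q$, and carries the support of $b$ into the tubes $Q'\times I$. Then
$$b=\sigma^{-1}\,b'\,\sigma,\qquad b'=\sigma b\sigma^{-1}\in G(W^{(j)}).$$

Fragmenting along the last coordinate writes $\sigma$ as a product of two isotopies. Each is supported in a finite disjoint union of boxes of diameter less than $\delta$. Thus $b$ has five factors, and we take $j$ from the block assigned to the middle one.

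Each of the other four is a product of commuting pieces, one for each small box. Every piece is supported in some $W^{(i)}$ from the assigned block. Collect and sort the pieces by index. Doing this for each $b$ gives (5). ∎

## 8. The Drain

Let $H$ be the universal cover of the identity component of $\operatorname{Diff}_c(U)$. The following is the argument of [BIP] for portable manifolds, applied to isotopies.

**Lemma 8.1.** *Every element of $H$ is a product of two commutators.*

*Proof.* We use the following result [BIP, Theorem 2.2]. Suppose that $H_0\le H$ and $F\in H$, and that the subgroups $F^iH_0F^{-i}$, $i\ge0$, commute pairwise. Then every element of $[H_0,H_0]$ is a product of two commutators in $H$.

A given element of $H$ is supported in a smaller concentric open handlebody $U_0$. The subgroup $H_0$ of classes supported in $U_0$ is perfect, by Thurston [Th]. Take a concentric handlebody $U_1$ with $\overline U_0\subset U_1$ and $\overline U_1\subset U$. Shrinking to the spine and pushing the spine off itself gives $F\in H$ with $F(U_1)\subset U_1\setminus\overline U_0$. The sets $F^iU_0$ are then pairwise disjoint. ∎

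*Proof of Proposition 4.3.* Each generator $y$ has two half-edges at the vertex of $B$, an initial one $y^-$ and a terminal one $y^+$. In a word, the letter $y$ has left end $y^+$ and right end $y^-$, and $y^{-1}$ has them reversed.

Each half-edge is the left end of one letter of $r$ and the right end of one letter. The cyclic order at the vertex passes from the right end of a letter to the left end of the next letter. Number the half-edges $1,\dots,l$ in this order, starting at the left end of the first letter of $r$. Then $l$ is the right end of the last letter.

Suppose that an element $b_y\in G$ is given for each generator. In the word $r$, rewrite the positive occurrence of $y$ as
$$(yb_y^{-1}y^{-1})\,y\,b_y .$$
This does not change the value of $r$. Let $\lambda_i'$ be the factor inserted where half-edge $i$ is a left end, and $\lambda_i''$ the factor inserted where it is a right end. One of the two is trivial. So $\lambda_i=\lambda_i'\lambda_i''$ equals $b_y$ when $i=y^-$, and $yb_y^{-1}y^{-1}$ when $i=y^+$.

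Define $\theta_1=\lambda_1'$ and $\theta_{i+1}=\theta_i\lambda_i''\lambda_{i+1}'$. Replace each lift $y$ by $\theta_{y^+}\,y\,\theta_{y^-}^{-1}$. Between consecutive letters of $r$ this inserts $\theta_i^{-1}\theta_{i+1}=\lambda_i''\lambda_{i+1}'$, exactly as the rewriting did. The two words differ only at the right end. Hence the new relator is
$$r\,(\lambda_1\cdots\lambda_l)^{-1}. \tag{6}$$

Now assign an element $\xi\in H$ to each edge of $\Gamma$. Let $b_y$ be the product, over the $y$-edges, of the elements $(e_a)_*\xi$, where $a$ is the initial vertex of the edge. The images of the $e_a$ are disjoint and $ye_a=e_b$ along edges. Therefore
$$\lambda_1\cdots\lambda_l=\prod_a(e_a)_*\Lambda_a ,$$
where $\Lambda_a$ is the ordered product of the elements on the edges at $a$, inverted on incoming edges.

Cap off the ribbon surface of $\Gamma$ and pass to the dual cell structure. The assignment is then an $H$-valued function on oriented edges, and $\Lambda_a$ is its product around the face dual to $a$.

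Removing the face dual to $0$ leaves a surface of genus at least 2 with one boundary component. Its boundary is a product of at least two commutators of free generators. By Lemma 8.1, its fundamental group has a homomorphism to $H$ with any desired boundary value. So we can choose the assignment with $\Lambda_a=1$ for $a\ne0$ and $(e_0)_*\Lambda_0=c^{-1}$. By (6), the new relator is $rc$. ∎

## 9. Comments on the hypotheses

The bound on the genus is sharp. Over the sphere only trivial bundles are flat. Over the torus, take a principal $T^n$-bundle with nonzero Euler class $e\in\mathbb Z^n$. Its monodromy is trivial, and the classical rotation vector argument shows that it is not flat.

Indeed, a flat structure would give two commuting diffeomorphisms of $T^n$, isotopic to the identity, whose lifts to $\mathbb R^n$ have commutator equal to translation by $\pm e$. They preserve a common probability measure. Mean displacement with respect to this measure is a homomorphism from the group generated by the lifts to $\mathbb R^n$. It vanishes on commutators, which forces $e=0$.

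The assumption $n\ge5$ enters through the inequality $d\le n-3$. We have no corresponding argument in lower dimensions. In particular, the question in [MT] for surface bundles over surfaces is not addressed here.

The assumption on the monodromy is used only in Lemma 6.1. It supplies closed loops in a leaf along which a neighborhood of the 1-skeleton of $M$ returns to itself, and the Drain needs such loops. When the outer action is faithful they do not exist, and the method gives no information.
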